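\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand{\defeq}{\mathrel{:=}}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
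\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{The Converse of the Oka-Grauert Principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(X\) be a complex manifold on which the holomorphic and topological classifications of principal bundles agree, for every complex Lie group. We prove that this forces \(X\) to be Stein in dimensions one and two, and in no higher dimension. For each \(n\geq 3\), we construct a contractible Riemann domain over \(\C^n\) which is not Stein, and on which every holomorphic principal bundle is trivial. We then give two corrected converses to Grauert's theorem, valid in all dimensions. The manifold \(X\) is Stein if it is holomorphically separable, or if its fundamental group is finitely generated and its structure sheaf has no higher cohomology.
\end{abstract}

\maketitle
\tableofcontents

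\section{Introduction}

The classical Oka-Grauert principle compares holomorphic and topological bundles on a Stein manifold. More precisely, for a complex manifold \(X\) and a complex Lie group \(G\), there is a forgetful map
\begin{equation}\label{eq:OG}
H^1(X,\cO^G)\longrightarrow H^1(X,\mathcal C^G)
\end{equation}
from isomorphism classes of holomorphic principal \(G\)-bundles to isomorphism classes of topological ones. If \(X\) is Stein, this map is bijective. The case \(G=\C^*\) goes back to Oka, and the general case is due to Grauert \cite{Grauert}. Cartan's Theorem B is well known to characterise Stein manifolds, and the \textit{converse problem} for the Oka-Grauert principle asks whether Grauert's theorem does so too.

For open subsets of Stein manifolds the answer has been known since the 1970s. In dimension two, Kajiwara and Nishihara \cite{KN} proved that such a subset is Stein if it satisfies the principle for a single group of positive dimension. In arbitrary dimension, Leiterer \cite{Leiterer} proved that an open subset \(X\) of a Stein manifold is Stein if \(H^1(X,\cO)=0\) and every topologically trivial holomorphic vector bundle on \(X\) is holomorphically trivial. Abe \cite{Abe07,Abe11} later obtained criteria involving only line bundles or a single group, and versions inside Stein spaces, assuming that \(H^q(X,\cO)=0\) for \(2\leq q<\dim X\). All of these results use an ambient Stein space, which supplies both holomorphic functions and boundary points. To our knowledge, the problem has remained open for general complex manifolds, and even for Riemann domains over \(\C^3\).

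In this article, we solve the converse problem in every dimension. The answer is negative from dimension three onwards. The difficulty in finding a counterexample is that vector bundles detect missing points, however large their codimension (see Example \ref{ex:punctured}). We therefore work with a Riemann domain which misses no point of \(\C^n\). Its first sheet is the complement of a sequence of slits, and the slits are covered by further sheets. The construction rests on the fact that for \(n\geq3\), the boundary of an \(n\)-dimensional polydisc can be divided into two parts, each of which has the shape of a Hartogs figure filling the whole polydisc. We leave one part open, and attach a new sheet along the other. Siu's extension theorem \cite{Siu71,Siu74} then shows that every vector bundle comes from a coherent sheaf on \(\C^n\), and the additional sheets force this sheaf to be locally free.

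We also study what has to be added to the Oka-Grauert principle to make the converse true. An abstract manifold is not given with any non-constant holomorphic functions, so the main task here is to produce them. We do this by showing that the common level sets of all holomorphic functions are parallelisable submanifolds, and then examining their Lie algebras of vector fields.

We now describe the contents of each section.

In Section \ref{sec:prelim}, we collect some first consequences of the principle, together with the extension theorems for reflexive sheaves that we need. We say that \(X\) \textit{satisfies the Oka-Grauert principle} if \eqref{eq:OG} is bijective for every complex Lie group \(G\).

Section \ref{sec:domain} contains the construction of the Riemann domain, which is given by explicit inequalities. In Section \ref{sec:bundles} we determine its functions and bundles, and obtain our main result:

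\begin{theorem}\label{thm:main}
For every \(n\geq 3\), there is a contractible complex manifold \(X\) with a surjective, non-injective, locally biholomorphic map \(\pi\colon X\to\C^n\), such that
\begin{enumerate}
\item every holomorphic function on \(X\) is the pullback of an entire function;
\item for every complex Lie group \(G\), every holomorphic principal \(G\)-bundle on \(X\) is holomorphically trivial.
\end{enumerate}
In particular, \(X\) satisfies the Oka-Grauert principle and is not Stein.
\end{theorem}

Sections \ref{sec:level} and \ref{sec:criteria} are independent of this construction. The first describes the level sets of holomorphic functions, and the second uses them to prove the following:

\begin{theorem}\label{thm:positive}
Let \(X\) be a connected complex manifold of dimension \(n\) which satisfies the Oka-Grauert principle. Then \(X\) is Stein in each of the following cases:
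\begin{enumerate}
\item holomorphic functions separate the points of \(X\);
\item \(n\leq 2\);
\item \(\pi_1(X)\) is finitely generated, and \(H^q(X,\cO)=0\) for \(2\leq q\leq n-1\).
\end{enumerate}
\end{theorem}

\begin{corollary}
The Oka-Grauert principle characterises Stein manifolds among connected complex manifolds of dimension \(n\) if and only if \(n\leq 2\).
\end{corollary}

Finally, Section \ref{sec:further} mentions some variants of the problem that our arguments do not reach.

\section{Preliminaries from complex analysis}\label{sec:prelim}

In this section, we fix terminology and recall the results on bundles and sheaves that are used later. Manifolds are Hausdorff and second countable. Lie groups are finite-dimensional, and vector bundles have finite rank. A \textit{Riemann domain} over \(\C^n\) is a connected complex manifold with a locally biholomorphic map to \(\C^n\).

\subsection{The Oka-Grauert principle}

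In Sections \ref{sec:level} and \ref{sec:criteria}, the principle enters only through the following lemma. It needs only the groups \(\GL_r(\C)\) and \(\C\).

\begin{lemma}\label{lem:summand}
Let \(X\) be a connected complex manifold which satisfies the Oka-Grauert principle.
\begin{enumerate}
\item Every holomorphic vector bundle on \(X\) is a direct summand of a trivial one.
\item For every holomorphic vector bundle \(E\) we have \(H^1(X,E)=0\). Hence short exact sequences of holomorphic vector bundles split.
\item If \(g_1,\ldots,g_s\in\cO(X)\) have no common zero, then \(\sum g_ih_i=1\) for some \(h_1,\ldots,h_s\in\cO(X)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(E\) be a holomorphic vector bundle. Since \(X\) has finite dimension, there is a topological vector bundle \(E'\) such that \(E\oplus E'\) is trivial. By the surjectivity of \eqref{eq:OG} we may take \(E'\) to be holomorphic, and by injectivity \(E\oplus E'\) is then holomorphically trivial. This proves (1). The principle for the additive group \(\C\) says that \(H^1(X,\cO)=0\), so (2) follows from (1). For (3), split the surjection \((g_1,\ldots,g_s)\colon\cO^s\to\cO\).
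\end{proof}

\begin{example}\label{ex:punctured}
For \(n\geq3\), the manifold \(\C^n\setminus\{0\}\) has \(H^1(\cO)=0\), and all its holomorphic and topological line bundles are trivial. However, the coordinate functions violate Lemma \ref{lem:summand}(3), so it does not satisfy the Oka-Grauert principle.
\end{example}

\subsection{Hartogs figures and reflexive sheaves}

We write \(\norm{\cdot}\) for the maximum norm on \(\C^N\), and put \(\Delta^N(R)\defeq\{\zeta\in\C^N:\norm{\zeta}<R\}\).

\begin{definition}
Let \(D\subseteq\C^m\) be a convex open set, and let \(D_0\subseteq D\) be a non-empty open subset. Let \(N\geq1\) and \(0<r<R\leq\infty\). The associated \textit{Hartogs figure} is
\[
H\defeq\{(u,\zeta)\in D\times\Delta^N(R): u\in D_0\text{ or }\norm{\zeta}>r\}.
\]
We call \(D\) its \textit{base}, \(\zeta\) its \textit{fibre variable}, and \(\widehat H\defeq D\times\Delta^N(R)\) its \textit{hull}.
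\end{definition}

By Hartogs' theorem, the restriction map \(\cO(\widehat H)\to\cO(H)\) is bijective. Recall that a coherent sheaf \(\cF\) is \textit{reflexive} if the natural map \(\cF\to\cF^{\vee\vee}\) is an isomorphism. The following consequence of Hartogs' theorem is standard.

\begin{lemma}\label{lem:hartogs}
Let \(H\) be a Hartogs figure, and let \(\cF\) and \(\cG\) be reflexive sheaves on \(\widehat H\). Then every isomorphism \(\cF|_H\to\cG|_H\) extends uniquely to an isomorphism \(\cF\to\cG\).
\end{lemma}

\begin{proof}
It is enough to show that every morphism extends uniquely, since we can then apply this to the inverse and to the two composites. Let \(D'\) be a relatively compact convex open subset of \(D\) which meets \(D_0\), and let \(r<R'<R\). Then \(H'\defeq H\cap(D'\times\Delta^N(R'))\) is a Hartogs figure, and its hull is relatively compact in \(\widehat H\). By Cartan's Theorem A, there is a presentation \(\cO^b\to\cO^a\to\cF\otimes\cG^\vee\to0\) on \(\widehat{H'}\). Since \(\cG\) is reflexive, dualising gives an exact sequence
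\[
0\to\mathcal Hom(\cF,\cG)\to\cO^a\to\cO^b .
\]
Hartogs' theorem now shows that sections of \(\mathcal Hom(\cF,\cG)\) extend uniquely from \(H'\) to \(\widehat{H'}\). We exhaust \(\widehat H\) by an increasing sequence of such hulls. The extensions are compatible by uniqueness.
\end{proof}

Extending a bundle, rather than a morphism, requires at least two fibre variables. We use the following case of Siu's theorem; see also its use in \cite[Section 4]{ASW}.

\begin{theorem}[\cite{Siu71}, {\cite[p.~225]{Siu74}}]\label{thm:siu}
Let \(H\) be a Hartogs figure with \(m=1\), \(N\geq2\) and \(R<\infty\), and let \(E\) be a holomorphic vector bundle on \(H\). Then there is a coherent sheaf on \(\widehat H\) which is isomorphic to \(E\) over \(D\times\{r<\norm{\zeta}<R\}\).
\end{theorem}

\begin{corollary}\label{cor:siu}
In the situation of Theorem \ref{thm:siu}, there is a reflexive sheaf \(\cF\) on \(\widehat H\) with \(E\cong\cF|_H\).
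\end{corollary}

\begin{proof}
Let \(\cF\) be the double dual of the sheaf in the theorem, and let \(B\subseteq D_0\) be a non-empty convex open set. If we count \(\zeta_1\) among the base variables, then \(B\times\{r<\norm{\zeta}<R\}\) is a Hartogs figure with hull \(B\times\Delta^N(R)\). By Lemma \ref{lem:hartogs}, the isomorphism between \(E\) and \(\cF\) extends uniquely to this hull. By uniqueness, the extensions for different \(B\) agree on overlaps.
\end{proof}

\section{A Riemann domain from Hartogs figures}\label{sec:domain}

In this section, we construct the manifold of Theorem \ref{thm:main} and compute its homotopy type. Fix \(n\geq3\), and write points of \(\C^n\) as \((t,z,w)\in\C\times\C\times\C^{n-2}\). Everything is defined in terms of the two continuous convex functions
\[
\varphi\defeq\max\{\re t,\abs{z}\},\qquad \psi\defeq\max\{\im t,\norm{w}\}.
\]

\subsection{The slit domain}

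\begin{definition}
For an integer \(k\geq1\), the \(k\)th \textit{slit} is \(A_k\defeq\{\varphi=k,\ \psi\leq k\}\). The \textit{slit domain} is
\[
S\defeq\C^n\setminus\bigcup_{k\geq1}A_k .
\]
\end{definition}

The slits form a locally finite family of closed sets, so \(S\) is open. The set \(\{\varphi<k,\ \psi<k\}\) is biholomorphic to a polydisc, and \(A_k\) is one of the two parts of its boundary mentioned in the introduction.

To extend bundles from \(S\), we use a cover adapted to the slits. For \(k\geq0\), put \(P_k\defeq\{\varphi<k+1\}\). These open sets increase to \(\C^n\). Define
\[
L_0\defeq P_0,\qquad L_k\defeq P_k\setminus\{\varphi\leq k,\ \psi\leq k\}\quad(k\geq1).
\]

\begin{lemma}\label{lem:cover}
The open sets \(L_k\) have the following properties.
\begin{enumerate}
\item \(S=\bigcup_{k\geq0}L_k\).
\item If \(j<k\), then \(L_j\cap L_k=\{\varphi<j+1,\ \psi>k\}\). This set is contained in \(L_i\) whenever \(j\leq i\leq k\).
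\item \(L_k\cap L_{k+1}\) is a Hartogs figure with hull \(P_k\).
\item For \(k\geq1\), let \(B_k\defeq\{\re t<k+1\}\times\Delta^{n-1}(k+1)\). Then \(L_k\cup B_k=P_k\), and \(L_k\cap B_k\) is a Hartogs figure with fibre variable \((z,w)\) and hull \(B_k\).
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The slit \(A_j\) is disjoint from \(P_k\) if \(j>k\), and is contained in \(\{\varphi\leq k,\ \psi\leq k\}\) if \(j\leq k\). Hence \(L_k\subseteq S\). Conversely, let \(x\in S\), and let \(k\) be the integer part of \(\varphi(x)\geq0\). If \(k=0\), then \(x\in L_0\). If \(k\geq1\), then \(x\notin A_k\) gives \(\varphi(x)>k\) or \(\psi(x)>k\), so \(x\in L_k\).

(2) A point of \(P_j\) has \(\varphi<k\), so it lies in \(L_k\) exactly when \(\psi>k\). In that case it lies in \(L_i\) for \(j\leq i\leq k\).

(3) By (2), we can take the base \(D=\{(t,z):\re t<k+1,\ \abs z<k+1\}\) and the subset \(D_0=D\cap\{\im t>k+1\}\), with fibre variable \(w\), \(r=k+1\) and \(R=\infty\).

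(4) The first claim holds because \(\{\varphi\leq k,\ \psi\leq k\}\subseteq B_k\subseteq P_k\). For the second, take \(D=\{\re t<k+1\}\) and \(D_0=\{t\in D:\re t>k\text{ or }\im t>k\}\), with \(r=k\) and \(R=k+1\).
\end{proof}

\subsection{Main example: attaching the sheets}

For \(k\geq1\), put
\[
V_k\defeq\{\varphi<k+1,\ \psi<k\},\qquad W_k\defeq\{k<\varphi<k+1,\ \psi<k\}.
\]
The sets \(V_k\) are convex and increase to \(\C^n\). The sets \(W_k\) are pairwise disjoint, and \(W_k\subseteq S\cap V_k\).

\begin{lemma}\label{lem:window}
The set \(W_k\) is a Hartogs figure with hull \(V_k\).
\end{lemma}

\begin{proof}
Take the base \(D=\{(t,w):\re t<k+1,\ \im t<k,\ \norm w<k\}\) and the subset \(D_0=D\cap\{\re t>k\}\), with fibre variable \(z\), \(r=k\) and \(R=k+1\).
\end{proof}

\begin{definition}\label{def:X}
Let \(X\) be the quotient of the disjoint union \(S\sqcup\bigsqcup_{k\geq1}V_k\) in which, for each \(k\), the copy of \(W_k\) in \(S\) is identified with the copy of \(W_k\) in \(V_k\). Let \(\pi\colon X\to\C^n\) be the map induced by the inclusions.
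\end{definition}

We regard \(S\) and the \(V_k\) as open subsets of \(X\), and call them its \textit{sheets}. Inside \(X\) we have \(S\cap V_k=W_k\), and \(V_j\cap V_k=\emptyset\) for \(j\neq k\).

\begin{proposition}\label{prop:manifold}
The space \(X\) is a complex manifold, and \(\pi\) is locally biholomorphic, surjective and not injective.
\end{proposition}

\begin{proof}
There are countably many sheets, and \(\pi\) maps each of them homeomorphically onto an open subset of \(\C^n\). So for the first two claims, we only have to check that \(X\) is Hausdorff.

Points with different images under \(\pi\) have disjoint neighbourhoods. Consider two distinct points with the same image \(x\). They do not lie on a common sheet. If they lie on \(V_j\) and \(V_k\), then these sheets separate them. Otherwise one lies on \(S\) and the other on some \(V_k\), and \(x\notin W_k\). Then \(\varphi(x)\leq k\) and \(\psi(x)<k\). Since \(x\notin A_k\), we get \(\varphi(x)<k\). The open subsets \(\{\varphi<k\}\) of the two sheets are disjoint in \(X\), and they separate the two points.

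The map \(\pi\) is surjective because the sets \(V_k\) cover \(\C^n\). The origin lies in \(S\) and in every \(V_k\), but in no \(W_k\), so it has infinitely many preimages.
\end{proof}

\begin{proposition}\label{prop:contractible}
The manifold \(X\) is contractible.
\end{proposition}

\begin{proof}
For \(s\in[0,1]\), the map
\[
(t,z,w)\mapsto\bigl(t+is\max\{0,\varphi+1-\im t\},\,z,\,w\bigr)
\]
preserves \(\varphi\) and does not decrease \(\psi\). It therefore maps \(S\) to itself. These maps retract \(S\) onto the convex set \(\{\im t\geq\varphi+1\}\), which is contained in \(S\) because \(\psi>\varphi\) on it. Similarly, the maps
\[
(t,z,w)\mapsto\bigl(t+s\max\{0,k+\tfrac12-\re t\},\,z,\,w\bigr)
\]
retract \(W_k\) onto the convex set \(V_k\cap\{\re t\geq k+\frac12\}\). Hence \(S\), \(W_k\) and \(V_k\) are all contractible.

Let \(X_k\) be the union of the sheets \(S,V_1,\ldots,V_k\). Then \(X_k=X_{k-1}\cup V_k\) and \(X_{k-1}\cap V_k=W_k\). By van Kampen's theorem, the Mayer-Vietoris sequence and induction, each \(X_k\) is simply connected and has the homology of a point. The same then holds for their increasing union \(X\), and we conclude by the theorems of Hurewicz and Whitehead.
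\end{proof}

\section{Bundles on the Riemann domain}\label{sec:bundles}

We now prove Theorem \ref{thm:main}. Throughout this section, \(\pi\colon X\to\C^n\) is the Riemann domain of Definition \ref{def:X}.

\subsection{Functions and vector bundles}

\begin{proposition}\label{prop:functions}
The map \(\pi^*\colon\cO(\C^n)\to\cO(X)\) is bijective.
\end{proposition}

\begin{proof}
Injectivity is clear. Let \(f\in\cO(X)\). By Lemma \ref{lem:cover}(3), the restriction of \(f\) to \(L_k\cap L_{k+1}\subseteq S\) extends to a function \(f_k\in\cO(P_k)\). Both \(f_k\) and \(f_{k+1}\) agree with \(f\) on the non-empty open set \(L_k\cap L_{k+2}\), by Lemma \ref{lem:cover}(2). So they agree on the convex set \(P_k\), and the \(f_k\) define an entire function \(g\). The functions \(f\) and \(g\circ\pi\) agree on a non-empty open subset of the connected manifold \(X\), so they are equal.
\end{proof}

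\begin{proposition}\label{prop:slit}
Every holomorphic vector bundle \(E\) on \(S\) is isomorphic to the restriction of a reflexive sheaf on \(\C^n\).
\end{proposition}

\begin{proof}
We first find reflexive sheaves \(\cF_k\) on \(P_k\), with isomorphisms
\[
\alpha_k\colon E|_{L_k}\to\cF_k|_{L_k}.
\]
For \(k=0\), take \(\cF_0=E|_{L_0}\). Let \(k\geq1\). Since \(n-1\geq2\), Lemma \ref{lem:cover}(4) and Corollary \ref{cor:siu} show that \(E|_{L_k\cap B_k}\) extends to a reflexive sheaf on \(B_k\). Gluing this sheaf to \(E|_{L_k}\) gives \(\cF_k\).

By Lemma \ref{lem:cover}(3) and Lemma \ref{lem:hartogs}, the isomorphism \(\alpha_{k+1}\circ\alpha_k^{-1}\) over \(L_k\cap L_{k+1}\) extends to an isomorphism \(\cF_k\to\cF_{k+1}|_{P_k}\). Since the \(P_k\) increase to \(\C^n\), these isomorphisms identify all the \(\cF_k\) with restrictions of a single reflexive sheaf \(\cF\) on \(\C^n\). After this identification, \(\alpha_k=\alpha_{k+1}\) on \(L_k\cap L_{k+1}\). For \(j<k\), Lemma \ref{lem:cover}(2) then gives \(\alpha_j=\alpha_{j+1}=\cdots=\alpha_k\) on \(L_j\cap L_k\). By Lemma \ref{lem:cover}(1), the \(\alpha_k\) glue to an isomorphism \(E\to\cF|_S\).
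\end{proof}

The sheaf \(\cF\) may have singular points on the slits. The remaining sheets rule this out.

\begin{theorem}\label{thm:vector}
Every holomorphic vector bundle on \(X\) is holomorphically trivial.
\end{theorem}

\begin{proof}
Let \(E\) be such a bundle. By Proposition \ref{prop:slit}, there is a reflexive sheaf \(\cF\) on \(\C^n\) and an isomorphism \(E\to\pi^*\cF\) over the sheet \(S\). By Lemmas \ref{lem:window} and \ref{lem:hartogs}, its restriction to \(W_k\) extends to an isomorphism over the sheet \(V_k\). The sheets meet only in the sets \(W_k\), so we obtain an isomorphism \(E\cong\pi^*\cF\) on \(X\). Since \(\pi\) is surjective and locally biholomorphic, \(\cF\) is locally free. It is therefore trivial by Grauert's theorem on \(\C^n\), and so is \(E\).
\end{proof}

\begin{corollary}\label{cor:H1}
We have \(H^1(X,\cO)=0\).
\end{corollary}

\begin{proof}
In the exact sequence \(H^1(X,\Z)\to H^1(X,\cO)\to H^1(X,\cO^*)\), the outer terms vanish by Proposition \ref{prop:contractible} and Theorem \ref{thm:vector}.
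\end{proof}

\subsection{Principal bundles}

We pass to arbitrary structure groups using the Levi decomposition. Recall that if \(G'\) is a closed normal complex subgroup of \(G\), then a holomorphic principal \(G\)-bundle reduces to \(G'\) as soon as the associated \(G/G'\)-bundle is holomorphically trivial.

\begin{theorem}\label{thm:principal}
Let \(G\) be a complex Lie group. Then every holomorphic principal \(G\)-bundle on \(X\) is holomorphically trivial.
\end{theorem}

\begin{proof}
Let \(Q\) be such a bundle. Suppose first that \(G\) is connected and semisimple. Then \(G\) is a reductive algebraic subgroup of some \(\GL_r(\C)\), so \(Y\defeq\GL_r(\C)/G\) is an affine variety. The \(\GL_r(\C)\)-bundle associated with \(Q\) is trivial by Theorem \ref{thm:vector}. Hence \(Q\) is the pullback of the \(G\)-bundle \(\GL_r(\C)\to Y\) along a holomorphic map \(g\colon X\to Y\). Embed \(Y\) as a closed subvariety of some \(\C^M\). By Proposition \ref{prop:functions}, we have \(g=g'\circ\pi\) for a holomorphic map \(g'\colon\C^n\to\C^M\), which takes values in \(Y\) because \(\pi\) is surjective. So \(Q\) is pulled back from \(\C^n\), and is trivial by Grauert's theorem.

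Next suppose that \(G\) is connected, simply connected and solvable. If \(G\) is non-trivial, it has a closed normal subgroup of the same kind with quotient \(\C\). By Corollary \ref{cor:H1}, \(Q\) reduces to this subgroup. So \(Q\) is trivial, by induction on \(\dim G\).

Now let \(G\) be arbitrary. Since \(X\) is simply connected, \(Q\) reduces to the identity component, so we may assume that \(G\) is connected. The obstruction to lifting \(Q\) to the universal cover of \(G\) lies in \(H^2(X,\pi_1(G))=0\). So we may also assume that \(G\) is simply connected. Its radical is then closed, simply connected and solvable, and the quotient is semisimple. By the first case \(Q\) reduces to the radical, and by the second it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The listed properties are Propositions \ref{prop:manifold}, \ref{prop:contractible} and \ref{prop:functions}, and Theorem \ref{thm:principal}. Since \(X\) is contractible, all topological principal bundles on it are trivial as well. So both sides of \eqref{eq:OG} consist of one element. Holomorphic functions do not separate the points of \(\pi^{-1}(0)\), so \(X\) is not Stein.
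\end{proof}

\begin{remark}
The manifold \(X\) satisfies both bundle-theoretic hypotheses of Leiterer's theorem. That theorem therefore does not extend from open subsets of \(\C^n\) to Riemann domains over \(\C^n\), for any \(n\geq3\).
\end{remark}

\section{Level sets of holomorphic functions}\label{sec:level}

We turn to the positive results. In this section and the next, \(X\) is an arbitrary connected complex manifold of dimension \(n\) which satisfies the Oka-Grauert principle. Vector fields and \(1\)-forms are holomorphic unless we say otherwise. By Lemma \ref{lem:summand}(1), there are global vector fields \(e_1,\ldots,e_m\) and global \(1\)-forms \(\theta_1,\ldots,\theta_m\) on \(X\) such that
\begin{equation}\label{eq:frame}
v=\sum_a\theta_a(v)\,e_a\qquad\text{for every tangent vector }v.
\end{equation}

\subsection{The null distribution}

\begin{definition}
The \textit{null distribution} of \(X\) is the family of subspaces
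\[
\mathcal D_x\defeq\{v\in T_xX: df(v)=0\text{ for all }f\in\cO(X)\}.
\]
The \textit{level set} through a point \(x_0\) is
\[
F\defeq\{x\in X:f(x)=f(x_0)\text{ for all }f\in\cO(X)\}.
\]
\end{definition}

The next result is modelled on Nomizu's construction of local Killing fields \cite{Nomizu}.

\begin{proposition}\label{prop:null}
The null distribution \(\mathcal D\) is a holomorphic subbundle of \(TX\). It carries a flat holomorphic connection, whose flat local sections commute with every global vector field on \(X\).
\end{proposition}

\begin{proof}
Let \(c\) be the largest codimension of a subspace \(\mathcal D_x\). If \(c=0\), then \(\mathcal D=TX\). Otherwise, let \(I\subseteq\cO(X)\) be the linear span of the functions
\[
\det(\eta_af_b)_{1\leq a,b\leq c}=(df_1\wedge\cdots\wedge df_c)(\eta_1,\ldots,\eta_c),
\]
where the \(\eta_a\) are global vector fields and \(f_b\in\cO(X)\). By \eqref{eq:frame}, the common zeros of \(I\) are the points where \(\mathcal D_x\) has codimension less than \(c\). In particular \(I\neq0\). Apply a global vector field \(\eta\) to one of these determinants. The result is a sum of determinants of the same kind, in each of which one \(f_b\) is replaced by \(\eta f_b\), or one \(\eta_a\) by \([\eta,\eta_a]\). So \(I\) is stable under \(e_1,\ldots,e_m\). At a common zero of \(I\), every element of \(I\) would therefore vanish to infinite order, which is impossible. Hence \(\mathcal D\) has constant codimension \(c\), and is a subbundle.

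Let \(\xi\) be a local section of \(\mathcal D\), and let \(\eta\) be a global vector field. For \(f\in\cO(X)\) we have \([\eta,\xi]f=\eta(\xi f)-\xi(\eta f)=0\), so \([\eta,\xi]\) is again a section of \(\mathcal D\). By \eqref{eq:frame}, the formula
\[
\nabla\xi\defeq\sum_a\theta_a\otimes[e_a,\xi]
\]
defines a connection on \(\mathcal D\). The global functions \(\theta_a(\eta)\) are killed by \(\xi\), so
\[
[\eta,\xi]=\Bigl[\sum_a\theta_a(\eta)e_a,\ \xi\Bigr]=\sum_a\theta_a(\eta)[e_a,\xi]=\nabla_\eta\xi .
\]
This shows that flat sections commute with global vector fields. By the Jacobi identity, it also shows that the curvature vanishes on pairs of global vector fields. These span every tangent space, so \(\nabla\) is flat.
\end{proof}

\begin{lemma}\label{lem:level}
Let \(F\) be the level set through \(x_0\), and let \(c\) be the codimension of \(\mathcal D\).
\begin{enumerate}
\item There are \(f_1,\ldots,f_c\in\cO(X)\), with independent differentials at every point of \(F\), such that \(F\) is open and closed in \(\{f_1=\cdots=f_c=0\}\). Moreover, \(F\) is a closed submanifold with \(TF=\mathcal D|_F\).
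\item Every holomorphic vector bundle on \(X\) is trivial on \(F\). In particular, \(TF\) is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
If \(c=0\) then \(F=X\), and (1) is clear. Otherwise, choose \(f_1,\ldots,f_c\in\cO(X)\) vanishing at \(x_0\), and global vector fields \(\eta_1,\ldots,\eta_c\), such that \(\det(\eta_af_b)\) is non-zero at \(x_0\). This determinant is a global function, so it is non-zero on all of \(F\). Near any point of \(F\), the \(f_b\) are therefore part of a coordinate system, and \(\mathcal D\) is the common kernel of the \(df_b\). On a small coordinate polydisc, every \(f\in\cO(X)\) is then a function of \(f_1,\ldots,f_c\) alone. So \(F\) coincides there with \(\{f_1=\cdots=f_c=0\}\). Since \(F\) is closed, this proves (1).

By Lemma \ref{lem:summand}(1), a vector bundle on \(X\) is the image of an idempotent matrix with entries in \(\cO(X)\). This matrix is constant on \(F\), which gives (2).
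\end{proof}

\subsection{Cohomology of level sets}

\begin{proposition}\label{prop:cohlevel}
Suppose that \(H^q(X,\cO)=0\) for \(2\leq q\leq n-1\). Then every level set \(F\) satisfies \(\cO(F)=\C\) and \(H^1(F,\cO)=0\). In particular, \(F\) is connected.
\end{proposition}

\begin{proof}
We know that \(H^1(X,\cO)=0\). If \(X\) is compact, then \(F=X\) and we are done. If \(X\) is not compact, then \(H^n(X,\cO)=0\) by a theorem of Malgrange \cite{Malgrange}, so \(H^q(X,\cO)=0\) for all \(q\geq1\).

Let \(K\) be the Koszul complex of \(\cO_X\) on the functions \(f_1,\ldots,f_c\) of Lemma \ref{lem:level}, placed in degrees \(-c,\ldots,0\). Its terms have no higher cohomology, so its hypercohomology satisfies
\[
\mathbb H^1(X,K)=0,\qquad \mathbb H^0(X,K)=\cO(X)/(f_1,\ldots,f_c).
\]
Let \(Z\) be the common zero set of the \(f_b\). The sets \(U\defeq X\setminus(Z\setminus F)\) and \(U'\defeq X\setminus F\) form an open cover of \(X\), and \(K\) is exact on \(U\cap U'=X\setminus Z\). By the Mayer-Vietoris sequence, the restriction map \(\mathbb H^q(X,K)\to\mathbb H^q(U,K)\) is surjective. On \(U\), the complex \(K\) is a resolution of \(\cO_F\), so \(\mathbb H^q(U,K)=H^q(F,\cO)\). Hence \(H^1(F,\cO)=0\), and every holomorphic function on \(F\) extends to \(X\). Such a function is constant by the definition of \(F\).
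\end{proof}

The following lemma does not involve the Oka-Grauert principle. Its proof derives an approximation property from the vanishing of \(H^1\), as in Markoe's work on increasing unions \cite{Markoe}.

\begin{lemma}\label{lem:periods}
Let \(F\) be a complex manifold with \(\cO(F)=\C\) and \(H^1(F,\cO)=0\). Then every closed holomorphic \(1\)-form on \(F\) is zero.
\end{lemma}

\begin{proof}
The exact sequence \(0\to\C\to\cO\to\Omega^1_{\mathrm{closed}}\to0\) identifies the space of closed holomorphic \(1\)-forms with \(H^1(F,\C)=\Hom(H_1(F,\Z),\C)\). Suppose that this space is non-zero. Then \(\Hom(H_1(F,\Z),\Q)\neq0\), so there is a closed holomorphic form \(\alpha\neq0\) all of whose periods are rational.

Fix a closed coordinate ball \(B\subseteq F\). The operator \(\bar\partial\) is a continuous surjection from \(C^\infty(F)\) onto the Fr\'echet space of smooth \(\bar\partial\)-closed \((0,1)\)-forms. By the open mapping theorem, the image of \(\{u:\sup_B\abs u<1\}\) is a neighbourhood of zero. So there is a compact set \(B'\supseteq B\) such that this image contains every \(\bar\partial\)-closed form which vanishes near \(B'\). By scaling, for every \(\varepsilon>0\), any such form equals \(\bar\partial u\) for some \(u\) with \(\sup_B\abs u<\varepsilon\).

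Let \(U\) be a connected, relatively compact open neighbourhood of \(B'\). The image of \(H_1(U,\Z)\) in \(H_1(F,\Z)\) is finitely generated, because \(U\) lies in a compact submanifold with boundary. Hence, for some integer \(l\geq1\), the form \(l\alpha\) has integer periods on \(U\), and
\[
h\defeq\exp\Bigl(2\pi i\,l\int\alpha\Bigr)
\]
is a well-defined holomorphic function on \(U\). Choose \(\chi\in C_c^\infty(U)\) equal to \(1\) near \(B'\), and solve \(\bar\partial u=\bar\partial(\chi h)\) with \(\sup_B\abs u<\varepsilon\). The function \(\chi h-u\) is holomorphic on \(F\), so it is constant. Thus \(h\) is within \(\varepsilon\) of a constant on \(B\). As \(\varepsilon\) is arbitrary, \(h\) is constant on \(B\). So \(\alpha\) vanishes on \(B\), and hence on the connected manifold \(F\), which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:points}
Suppose that \(H^q(X,\cO)=0\) for \(2\leq q\leq n-1\), and that either \(n\leq2\) or \(\pi_1(X)\) is finitely generated. Then every level set is a single point.
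\end{proposition}

\begin{proof}
Let \(F\) be the level set through \(x_0\), and let \(\mathfrak g\) be the Lie algebra of vector fields on \(F\). By Lemma \ref{lem:level}(2) and Proposition \ref{prop:cohlevel}, \(TF\) is trivial and \(\cO(F)=\C\). So evaluation \(\mathfrak g\to T_xF\) is an isomorphism at every \(x\in F\). As \(F\) is connected, it suffices to show that \(\mathfrak g=0\).

An element \(\alpha\in\mathfrak g^*\) defines a \(1\)-form on \(F\) with \(d\alpha(\xi,\eta)=-\alpha([\xi,\eta])\) for \(\xi,\eta\in\mathfrak g\). By Proposition \ref{prop:cohlevel} and Lemma \ref{lem:periods}, it follows that
\[
\mathfrak g=[\mathfrak g,\mathfrak g].
\]
Lie algebras of dimension at most two are solvable, so this settles the case \(n\leq2\).

Now suppose that \(\pi_1(X)\) is finitely generated. We show that \(\mathfrak g\) is abelian. Let \(p\colon X'\to X\) be a covering of finite degree \(l\). The vector bundle \(p_*\cO_{X'}\) is trivial on \(F\) by Lemma \ref{lem:level}(2). So \(\cO(p^{-1}(F))\) is a reduced commutative algebra of dimension \(l\), and is isomorphic to \(\C^l\). Hence \(p^{-1}(F)\) has \(l\) components, and \(p\) is trivial over \(F\). This means that the image of \(\pi_1(F,x_0)\) lies in every finite index subgroup of \(\pi_1(X,x_0)\).

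By Malcev's theorem \cite{Malcev}, a finitely generated subgroup of \(\GL_r(\C)\) is residually finite. We apply this to the monodromy group of the flat bundle \(\mathcal D\), and conclude that \(\pi_1(F,x_0)\) has trivial monodromy. So \(TF=\mathcal D|_F\) has a flat frame \(\xi_1,\ldots,\xi_d\), which is a basis of \(\mathfrak g\).

Finally, \(\mathcal D\) is generated by global sections, and an element of \(\mathfrak g\) is determined by its value at \(x_0\). So every element of \(\mathfrak g\) is the restriction of a global section \(\eta\) of \(\mathcal D\). Locally, \(\xi_i\) is the restriction of a flat section of \(\mathcal D\), which commutes with \(\eta\) by Proposition \ref{prop:null}. Hence \(\mathfrak g\) is abelian, and \(\mathfrak g=[\mathfrak g,\mathfrak g]=0\).
\end{proof}

\begin{remark}
When \(X\) is compact, this argument is close to Winkelmann's proof that compact complex manifolds of positive dimension carry non-trivial holomorphic vector bundles \cite{Winkelmann}, which also reduces to the parallelisable case.
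\end{remark}

\section{Criteria for Steinness}\label{sec:criteria}

It remains to pass from separation of points to holomorphic convexity. We first place \(X\) inside a Stein manifold, using its normal bundle in the manner of Docquier and Grauert \cite{DG}. After that, we can exclude boundary points by the argument that is familiar for open subsets (compare \cite{Leiterer}). We need the existence of envelopes of holomorphy in the following form.

\begin{theorem}[Oka; see {\cite[Section 5.4]{Hormander}}]\label{thm:envelope}
Let \(U\) be a holomorphically separable Riemann domain over \(\C^M\). Then \(U\) is an open subset of a connected Stein manifold \(Y\), such that every holomorphic function on \(U\) extends to \(Y\).
\end{theorem}

\begin{proposition}\label{prop:separable}
If holomorphic functions separate the points of \(X\), then \(X\) is Stein.
\end{proposition}

\begin{proof}
The level sets are points, so \(\mathcal D=0\) by Lemma \ref{lem:level}. In other words, global functions give local coordinates at every point.

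We claim that finitely many functions suffice. The \(n\)-tuples which give coordinates at a fixed point form a dense open subset of the Fr\'echet space \(\cO(X)^n\). Given finitely many functions, consider the analytic set on which they fail to define an immersion, and choose a point on each of its countably many irreducible components. By Baire's theorem, some \(n\)-tuple gives coordinates at all of these points. Adding it to our functions lowers the dimension of the analytic set. After at most \(n+1\) steps, we obtain an immersion \(f\colon X\to\C^M\).

By Lemma \ref{lem:summand}(2), the subbundle \(df(TX)\subseteq X\times\C^M\) has a holomorphic complement \(N\). We identify \(X\) with the zero section of \(N\). The map
\[
\Phi\colon N\to\C^M,\qquad\Phi(x,v)\defeq f(x)+v,
\]
has invertible differential along \(X\). Let \(U\subseteq N\) be the set on which \(d\Phi\) is invertible. It is the complement of a proper analytic subset, so it is connected. Its points are separated by the functions pulled back from \(X\), together with the components of \(v\). Let \(Y\supseteq U\) be the Stein manifold of Theorem \ref{thm:envelope}. Every function in \(\cO(X)\) extends to \(U\) by pullback, and hence to \(Y\).

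The map \(v\colon U\to\C^M\) also extends to \(Y\), and the zero set of the extension meets \(U\) in \(X\). Since \(X\) is a connected manifold, it is an open subset of one irreducible component \(Y_0\) of this zero set. Suppose that there is a point \(y\in Y_0\setminus X\). As \(Y\) is Stein, there are \(g_1,\ldots,g_s\in\cO(Y)\) whose only common zero is \(y\). By Lemma \ref{lem:summand}(3), we have \(\sum g_ih_i=1\) on \(X\) for some \(h_i\in\cO(X)\). Extend the \(h_i\) to \(Y\). By the identity theorem, the equation holds on all of \(Y_0\), which is absurd at \(y\). So \(X=Y_0\) is a closed submanifold of \(Y\), and is therefore Stein.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Case (1) is Proposition \ref{prop:separable}. In cases (2) and (3), the hypotheses of Proposition \ref{prop:points} hold, since the cohomological condition is empty for \(n\leq2\). So holomorphic functions separate points, and case (1) applies.
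\end{proof}

\begin{remark}
By Theorem \ref{thm:positive}(3), the Riemann domain of Definition \ref{def:X} has \(H^q(X,\cO)\neq0\) for some \(2\leq q\leq n-1\). For \(n=3\), it is thus a contractible threefold with \(H^2(X,\cO)\neq0\) and no non-trivial holomorphic principal bundles.
\end{remark}

\section{Further Directions}\label{sec:further}

\subsection{Stronger Oka principles}

Stein manifolds also satisfy Oka principles for bundles with Banach Lie structure groups, and for sections of fibre bundles whose fibres are Oka manifolds. Theorem \ref{thm:main} makes no claim about either. Its proof depends on Theorem \ref{thm:siu}, and so on the structure group being finite-dimensional.

\subsection{Singular spaces}

Grauert's theorem holds on Stein spaces, so the converse problem makes sense in the presence of singularities. Our proof of Theorem \ref{thm:positive} applies the principle to the tangent bundle, and does not carry over as it stands. In view of Theorem \ref{thm:main}, the first case to consider is that of normal surfaces.

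\end{document}
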